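\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ini}{in}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
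\swapnumbers
\newtheorem{stmt}{}[subsection]

\begin{document}

\title{Nilpotent centralizers and their coadjoint representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group satisfying the standard hypotheses on the
characteristic, and let $C$ be the centralizer of a nilpotent element $e$ of
$\Lie(G)$. We prove that the index of $\Lie(C)$ is the rank of $G$, and that
the generic stabilizer of $C$ on $\Lie(C)^*$ is smooth. The first assertion is
Elashvili's conjecture. It was known in characteristic $0$ through case
analysis and machine computation; our proof is uniform and covers the positive
characteristics as well.

In characteristic $0$ we then prove a Chevalley theorem for centralizers. The
field of rational $C$-invariants on $\Lie(C)^*$ is isomorphic to the field of
invariants, on a Cartan subalgebra, of the centralizer of the Weyl group
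element attached to $e$ by Kazhdan and Lusztig.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group of rank $r$ over an algebraically
closed field $k$, and put $\g=\Lie(G)$. We assume that $G$ is $D$-standard; see
\S\ref{sub:standard}. This is no restriction in characteristic $0$. In
positive characteristic it allows $\GL_n$ and all semisimple groups in very
good characteristic.

McNinch and Testerman \cite{MT} used a Springer isomorphism to show that the
center of the centralizer of any element of $G$ or $\g$ is smooth. The center
acts trivially on the dual of the Lie algebra of the centralizer. Here we study
that coadjoint representation as a whole, and determine its generic stabilizer
and its rational invariants.

For a Lie algebra $\cc$ and $y\in\cc^*$, write $\cc_y$ for the radical of the
form $(\xi,\eta)\mapsto y([\xi,\eta])$. The \emph{index} of $\cc$ is the least
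value of $\dim\cc_y$.

\begin{theoremalpha}\label{thm:index}
For every element $x$ of $G$ or of $\g$, the Lie algebra of $C_G(x)$ has index
$r$.
\end{theoremalpha}

In characteristic $0$ this is Elashvili's conjecture; see \cite{Pa}. It was
proved for the classical groups by Yakimova \cite{Ya06}, whose argument also
works in odd characteristic. De Graaf \cite{dG} verified it by computer for the
exceptional groups. Charbonnel and Moreau \cite{CM} later gave a proof which
needs the computer only for a few rigid orbits. We know of no earlier proof
free of case analysis, and of none for the exceptional groups in all good
characteristics.

Now let $e\in\g$ be nilpotent, and put $C=C_G(e)$ and $\cc=\Lie(C)$. Consider a
\emph{generic lift}
\[
\gamma=e+ty_1+t^2y_2+\cdots\in\g[[t]]
\]
of $e$; the precise definition is in \S\ref{sub:lifts}. The centralizer of
$\gamma$ is a maximal torus $T$ of $G$ over $k((t))$. An invariant form on $\g$
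identifies $\g/[\g,e]$ with $\cc^*$, so $y_1$ determines a generic point
$y\in\cc^*$.

\begin{theoremalpha}\label{thm:stab}
\begin{enumerate}
\item[(a)] If $y'\in\cc^*$ and $\dim\cc_{y'}=r$, then the stabilizer of $y'$
in $C$ is a smooth group scheme.
\item[(b)] The identity component of the stabilizer of $y$ is the special fiber
of the connected N\'eron model of $T$.
\end{enumerate}
\end{theoremalpha}

For the next two results suppose that $k$ has characteristic $0$. Let $\h$ be a
Cartan subalgebra of $\g$, with Weyl group $W$. Over the field of Puiseux
series, $\gamma$ is conjugate to an element
\[
h=\sum_{i\ge1}h_i\,t^{i/m},\qquad h_i\in\h .
\]
The monodromy around $t=0$ carries $h$ to $wh$ for some $w\in W$, and we may
take for $m$ the order of $w$. The conjugacy class of $w$ is the one attached
to $e$ by Kazhdan and Lusztig \cite[\S9]{KL}. Once $w$ is fixed, $h$ is unique
up to the action of the centralizer $C_W(w)$.

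\begin{theoremalpha}\label{thm:chevalley}
The orbit of $h_1+\dots+h_m\in\h$ under $C_W(w)$ depends only on the $C$-orbit
of $y$. The resulting rational map $\cc^*\dashrightarrow\h/C_W(w)$ induces an
isomorphism
\[
k(\h)^{C_W(w)}\xrightarrow{\ \sim\ }k(\cc^*)^{C}.
\]
\end{theoremalpha}

For $e=0$ this is the birational form of Chevalley's restriction theorem. For
$e$ subregular in type $G_2$, the element $w$ has order $3$ and $C_W(w)$ is
cyclic of order $6$. If $a$ and $b$ are the coordinates of $h_1$ and $h_2$, the
field is $k(ab,a^6)$.

Let $0\ne f\in k[\g]^G$. The lowest non-zero homogeneous part of the function
$v\mapsto f(e+v)$ is a $C$-invariant polynomial ${}^e\!f$ on $\cc^*$, the
\emph{initial component} of $f$. Premet conjectured that the invariants of
$\cc$ always form a polynomial algebra. Panyushev, Premet and Yakimova
\cite{PPY} proved this in types $A$ and $C$, where suitable initial components
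are generators. The conjecture is false in general \cite{Ya07}. At the level of
fields, however, the initial components always suffice.

\begin{theoremalpha}\label{thm:initial}
In characteristic $0$, the field $k(\cc^*)^C$ is generated by the initial
components ${}^e\!f$ of the invariants $f\in k[\g]^G$.
\end{theoremalpha}

Finally, Theorem \ref{thm:index} has the following consequence for modular
representations.

\begin{theoremalpha}\label{thm:KW}
Suppose that $k$ has characteristic $p>0$. The largest dimension of a simple
$\cc$-module is $p^d$, where $d$ is the dimension of the Springer fiber of $e$.
\end{theoremalpha}

We prove nothing at bad primes. Theorems \ref{thm:chevalley} and
\ref{thm:initial} are proved only in characteristic $0$, and they do not
determine the \emph{ring} of invariants.

Several ingredients come from earlier work. The bound \ref{stmt:dim} is an
affine form of Steinberg's dimension count; in characteristic $0$ or large, the
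dimension of the affine Springer fiber of a generic lift was found by Yun
\cite{Yu21}. The use of the orbit of a regular point goes back to Kazhdan and
Lusztig \cite{KL}, Bezrukavnikov \cite{Be} and Ng\^o \cite{Ng}. Statement
\ref{stmt:closure}, which deals with the small characteristics, adapts the idea
of \cite{MT} to a torus over a discrete valuation ring. Statement
\ref{stmt:conjugate} is close to the transitivity questions of \cite{Yu21}, and
its proof relies on a theorem of Yun \cite{Yu14}.

Sections \ref{sec:groups} and \ref{sec:springer} collect the background.
Theorems \ref{thm:index}, \ref{thm:stab} and \ref{thm:KW} are proved in
\S\ref{sec:stabilizer}, and Theorems \ref{thm:chevalley} and \ref{thm:initial}
in \S\ref{sec:invariants}.

\section{Recollections: reductive groups}\label{sec:groups}

Write $p\ge0$ for the characteristic of $k$, and put $R=k[[t]]$ and $K=k((t))$.
Fix a Borel subgroup $B$ and a maximal torus in $B$ with Lie algebra $\h$. Let
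$\nn$ be the Lie algebra of the unipotent radical of $B$. Put $N=\dim\nn$ and
$\BB=G/B$, and let $\chi:\g\to\g/\!/G$ be the adjoint quotient.

\subsection{$D$-standard groups}\label{sub:standard}

The group $G$ is \emph{$D$-standard} if it is separably isogenous to a group
$C_H(D)^o$ of the following kind. The group $H$ is the product of a torus and a
semisimple group in very good characteristic, and $D\subset H$ is a
diagonalizable subgroup scheme. We use these known facts.

\begin{stmt}\label{stmt:facts}
\begin{enumerate}
\item[(a)] Centralizers of elements of $G$ and of $\g$ are smooth. The
connected centralizer of a semisimple element is $D$-standard. There is a
Springer isomorphism, i.e.\ a $G$-equivariant isomorphism from the nilpotent
variety to the unipotent variety.
\item[(b)] The elements of $\g$ whose centralizer is a maximal torus form a
dense open set; we call them \emph{regular semisimple}.
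\item[(c)] The map $\chi$ has a section whose values have centralizers of
dimension $r$.
\item[(d)] For nilpotent $e$, the variety $\BB_e$ of Borel subalgebras
containing $e$ has dimension $d=\frac12(\dim C_G(e)-r)$.
\end{enumerate}
\end{stmt}

For (a) see \cite[\S\S3.3, 3.4, 4.2]{MT}. A $D$-standard group has good
characteristic, and the quotients of its character and cocharacter lattices by
the root and coroot lattices have no $p$-torsion \cite[\S5]{He}. Under these
conditions (b) and (c) are in \cite[\S\S2--3]{Ri}. For (d) see
\cite[Theorem 10.11]{Ja}.

\begin{stmt}\label{stmt:stable}
Let $\gamma,\gamma'\in\g(K)$, with $\gamma$ regular semisimple and
$\chi(\gamma)=\chi(\gamma')$. Then $\gamma$ and $\gamma'$ are conjugate under
$G(K)$.
\end{stmt}

\begin{proof}
Over an algebraic closure of $K$, the semisimple part of $\gamma'$ is conjugate
to $\gamma$. Its centralizer is a torus, so the nilpotent part of $\gamma'$ is
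$0$. The transporter from $\gamma$ to $\gamma'$ is therefore a torsor for a
torus. Such a torsor is trivial, because $K$ is a $C_1$ field
\cite[X.7]{Se}.
\end{proof}

\subsection{Quasi-logarithms}

A \emph{quasi-logarithm} is a $G$-equivariant morphism $\lambda:G\to\g$ with
$\lambda(1)=0$ whose differential at $1$ is the identity. The term is from
\cite{KV}. The construction below is due to Bardsley and Richardson
\cite[\S9.3]{BR}, who used it to obtain Springer isomorphisms.

\begin{stmt}\label{stmt:qlog}
The group $G$ has a quasi-logarithm, and $\g$ has a non-degenerate
$G$-invariant symmetric bilinear form $\langle\ ,\ \rangle$.
\end{stmt}

\begin{proof}
Both properties are clear for a torus, and they pass to direct products.

They also pass in both directions along a separable isogeny $G_1\to G_2$, which
identifies the Lie algebras. A quasi-logarithm for $G_2$ pulls back to one for
$G_1$. Conversely, let $\lambda$ be one for $G_1$, and let $Z$ be the finite
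central kernel. Choose $\varphi\in k[G_1]^{G_1}$ which is $1$ at the identity
and $0$ at the other points of $Z$. Then
$g\mapsto\sum_{z\in Z}\varphi(zg)^2\lambda(zg)$ descends to a quasi-logarithm
for $G_2$.

A quasi-simple group in very good characteristic is separably isogenous to one
having a representation $\rho$ with non-degenerate trace form
\cite[I.5.3]{SS}. For that group, let $\lambda(g)$ be the orthogonal projection
of $\rho(g)-1$ to the Lie algebra. Thus both properties hold for the group $H$
in the definition of $D$-standard.

Finally, a quasi-logarithm for $H$ maps $C_H(D)^o$ into
$\Lie(H)^D=\Lie C_H(D)$. The form is non-degenerate on $\Lie(H)^D$ because $D$
is diagonalizable.
\end{proof}

\section{Recollections: affine Springer fibers}\label{sec:springer}

\subsection{Notation}

Let $I\subset G(R)$ be the inverse image of $B$, and put $\ii=\nn+t\g(R)$.
Write $\Fl=G(K)/I$ and $\Gr=G(K)/G(R)$, with their reduced structures, and let
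$o\in\Gr$ be the base point. We identify $\BB$ with $G(R)/I\subset\Fl$. For
$z=gI$ and $x=gG(R)$ put
\[
\ii_z=\Ad(g)\ii,\qquad \g[x]=\Ad(g)\g(R).
\]

Let $\gamma\in\g(R)$ be regular semisimple over $K$ and nilpotent modulo $t$.
Its affine Springer fibers are
\[
\Fl_\gamma=\{z\in\Fl\mid\gamma\in\ii_z\},\qquad
\Gr_\gamma=\{x\in\Gr\mid\gamma\in\g[x]\}.
\]
By the dimension of either one, we mean the supremum of the dimensions of its
intersections with Schubert varieties.

If $x=gG(R)\in\Gr_\gamma$, the reduction $e'$ of $\Ad(g^{-1})\gamma$ modulo $t$
is nilpotent. We call the orbit of $e'$ the \emph{type} of $x$. The fiber of
$\Fl_\gamma\to\Gr_\gamma$ over $x$ is isomorphic to $\BB_{e'}$. In particular,
this map is surjective.

\subsection{Springer actions}\label{sub:actions}

This subsection is used only in \S\ref{sec:invariants}. Let $k=\CC$, and let
$G$ be quasi-simple and simply connected, with affine Weyl group $W_a$.

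For a variety $Y$ of dimension at most $n$, let $Z_n(Y)$ be the $\Ql$-vector
space with basis the irreducible components of dimension $n$. This is the
$\ell$-adic Borel--Moore homology of $Y$ in degree $2n$.

Let $L$ be a reductive group. Suppose that $Y\to Y'$ is a base change of the
Springer resolution of the stack of nilpotent elements of $\Lie(L)$ modulo $L$.
The Weyl group of $L$ acts on the direct image of the constant sheaf, and hence
on $Z_n(Y)$. Since this action comes from a sheaf on $Y'$, it is compatible
with the following operations on $Y'$:
\begin{itemize}
\item inclusion of a closed subset, and restriction to an open subset;
\item smooth pull-back, and passage to a geometric generic fiber;
\item automorphisms of $\CC$ over $\overline\Q$.
\end{itemize}
The actions attached to the two factors of a fiber product over $Y'$ commute.

For a nilpotent orbit $\OO$, with $e\in\OO$ and $d=\dim\BB_e$, let $E_\OO$ be
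the space of $C_G(e)$-invariants in $Z_d(\BB_e)$. We need these parts of the
Springer correspondence \cite{BM}, \cite[Chapters 3 and 8]{CG}.

\begin{stmt}\label{stmt:springer}
\begin{enumerate}
\item[(a)] The $W$-module $E_\OO$ is irreducible and self-dual. It occurs
exactly once in $Z_d(\BB_e)$. It does not occur in the top homology of the
Springer fiber of any other orbit.
\item[(b)] The top homology of the Steinberg variety is the regular
$W$-bimodule, generated by the class of the diagonal. Its $E_\OO$-isotypic part
lies in the span of the components lying over $\overline\OO$.
\end{enumerate}
\end{stmt}

Let $P\supset I$ be a parahoric subgroup, with Weyl group $W_P\subset W_a$. The
map from $\Fl_\gamma$ to its image in $G(K)/P$ is a base change of the Springer
resolution for the reductive quotient of $P$. The actions of the groups $W_P$
so obtained generate an action of $W_a$ on the homology of $\Fl_\gamma$
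\cite{Lu}. The same construction applies when $\gamma$ varies in a family. The
action commutes with that of $T(K)$, where $T$ is the centralizer of $\gamma$.

\begin{stmt}\label{stmt:yun}
Let $d=\dim\Fl_\gamma$, and let $Z_d(\Fl_\gamma)$ be the space of finite linear
combinations of $d$-dimensional components. Its space of $T(K)$-coinvariants is
finite dimensional, and each translation in $W_a$ acts unipotently on that
space.
\end{stmt}

\begin{proof}
There are finitely many $T(K)$-orbits of components by \cite[\S3]{KL}.

Let $X_*\subset W_a$ be the lattice of translations. Yun's theorem
\cite[Theorems 1 and 2]{Yu14} says the following. The homology of $\Fl_\gamma$
has a finite filtration, stable under $W_a$ and $T(K)$, on whose quotients
$\Ql[X_*]^W$ acts through the homomorphism to $\Ql[\pi_0(T(K))]$ induced by a
surjection $X_*\to\pi_0(T(K))$.

Hence the only eigenvalue of $\Ql[X_*]^W$ on the coinvariants is the
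augmentation. The only character of $X_*$ lying over the augmentation is the
trivial one.
\end{proof}

\section{The generic stabilizer}\label{sec:stabilizer}

In this section the characteristic is again arbitrary.

\subsection{Smoothness of the closure of a torus}

\begin{stmt}\label{stmt:closure}
Let $T$ be a maximal torus of $G_{/K}$, with Lie algebra $\ttt\subset\g(K)$.
The schematic closure $\TT$ of $T$ in $G_{/R}$ is a smooth group scheme over
$R$, with Lie algebra $\Lambda=\ttt\cap\g(R)$.
\end{stmt}

\begin{proof}
Let $\lambda$ be a quasi-logarithm \ref{stmt:qlog}, and let $U\subset G$ be the
open neighborhood of $1$ on which it is \'etale. The module $\Lambda$ is a
direct summand of $\g(R)$ of rank $r$, so it defines a closed subscheme of
$\g_{/R}$ which is a vector bundle over $R$. The inverse image $Y$ of this
subscheme in $U_{/R}$ is closed in $U_{/R}$ and smooth over $R$ of relative
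dimension $r$.

By equivariance, $\lambda$ maps $T$ into the fixed points of $T$ on $\g_{/K}$,
that is, into $\ttt$. So $T\cap U_{/K}$ is an $r$-dimensional closed subvariety
of the smooth variety $Y_{/K}$. It is therefore a connected component of
$Y_{/K}$. Since $Y$ is regular, its closure $\TT\cap U_{/R}$ is a connected
component of $Y$.

Thus $\TT$ is smooth along the identity section, with Lie algebra $\Lambda$. A
flat group scheme of finite type with this property is smooth.
\end{proof}

\subsection{Generic lifts}\label{sub:lifts}

Let $k_0\subset k$ be a countable algebraically closed subfield over which $G$,
$B$, the invariant form and the nilpotent orbits are defined. Enlarging $k$
does not affect the theorems, so we assume that $k$ is uncountable.

Fix a nilpotent orbit $\OO$. An element $\gamma=e+ty_1+t^2y_2+\cdots$ of $\g(R)$
is a \emph{generic lift} if, for every $n$, the point
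$(e,y_1,\dots,y_{n-1})$ is a generic point of $\OO\times\g^{n-1}$ over $k_0$.

We fix such a $\gamma$. Every element of $\OO$ is conjugate to $e$, so it is
enough to treat this $e$. By \ref{stmt:facts}(b) and genericity, $\gamma$ is
regular semisimple. Write $T$ for its centralizer, and let $\ttt$, $\TT$ and
$\Lambda$ be as in \ref{stmt:closure}. Put $d=\dim\BB_e$, so that
\[
\dim\cc=r+2d,\qquad \dim\OO=2N-2d.
\]

Let $u$ be an element of the extended affine Weyl group, of length $l(u)$.
Define
\[
\Sigma_u=\{(\xi,b,z)\mid b\in\BB,\ z\in\Fl \text{ in relative position } u,\
\xi\in\ii_b\cap\ii_z\}.
\]
For large $n$ the condition on $\xi$ depends only on $\xi$ modulo $t^n$. We
regard $\Sigma_u$ as a variety by reducing $\xi$ modulo such a power $t^n$.

The pairs $(b,z)$ form an irreducible variety of dimension $N+l(u)$, and
$\ii_b\cap\ii_z$ has codimension $l(u)$ in $\ii_b$. So $\Sigma_u$ is
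irreducible, and its dimension is independent of $u$:
\begin{equation}\label{eq:dimSigma}
\dim\Sigma_u=2N+(n-1)\dim\g=\dim(\OO\times\g^{n-1})+2d.
\end{equation}

\begin{stmt}\label{stmt:dim}
We have $\dim\Fl_\gamma=d$ and $\dim\Gr_\gamma\le d$. The set $X$ of points of
$\Gr_\gamma$ of type $\OO$ meets each Schubert variety in a finite set.
\end{stmt}

\begin{proof}
Modulo $t^n$, the element $\gamma$ is a generic point of $\OO\times\g^{n-1}$.
By \eqref{eq:dimSigma}, the fiber of $\Sigma_u$ over $\gamma$ has dimension at
most $2d$. As $u$ varies, these fibers partition $\BB_e\times\Fl_\gamma$. Hence
$\dim\Fl_\gamma\le d$.

The map $\Fl_\gamma\to\Gr_\gamma$ is surjective, and its fibers over the points
of $X$ have dimension $d$. Since $o\in X$, the assertions follow.
\end{proof}

\subsection{A bound on the Pfaffian}

The alternating form $\omega(\xi,\eta)=\langle\gamma,[\xi,\eta]\rangle$ on
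$\g(K)$ has radical $\ttt$. Let $x\in\Gr_\gamma$ and put
$\Lambda_x=\ttt\cap\g[x]$. Then $\omega$ induces an $R$-valued form on
$\g[x]/\Lambda_x$. Let $j(x)$ be the valuation of its Pfaffian.

\begin{stmt}\label{stmt:pfaffian}
We have $j(o)\le\dim\Gr_\gamma$.
\end{stmt}

\begin{proof}
Apply the section of \ref{stmt:facts}(c) to $\chi(\gamma)$. This gives an
element of $\g(R)$ whose reduction has an $r$-dimensional centralizer in $\g$.
By \ref{stmt:stable} it equals $\Ad(g^{-1})\gamma$ for some $g\in G(K)$. Then
$x=gG(R)$ lies in $\Gr_\gamma$, and $j(x)=0$.

For lattices $L,L'$ in the same vector space, put
\[
[L:L']=\length(L/L\cap L')-\length(L'/L\cap L').
\]
We have $[\g[x]:\g(R)]=0$, because $\det\Ad(g)=1$. A change of basis multiplies
the Pfaffian by the determinant, so
\[
j(o)=j(o)-j(x)=[\g[x]/\Lambda_x:\g(R)/\Lambda]=[\Lambda:\Lambda_x]
\le\length(\Lambda/\Lambda\cap\Lambda_x).
\]

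The group $\TT(R)=T(K)\cap G(R)$ preserves $\Gr_\gamma$. For large $n$, it acts
on the orbit of $x$ through $\TT(R/t^n)$. By \ref{stmt:closure}, the latter is
a quotient of $\TT(R)$ and is a \emph{smooth} algebraic group over $k$, with
Lie algebra $\Lambda/t^n\Lambda$. The scheme-theoretic stabilizer of $x$ in it
has Lie algebra $(\Lambda\cap\g[x])/t^n\Lambda$. So the orbit of $x$ has
dimension at least $\length(\Lambda/\Lambda\cap\Lambda_x)$, which is at least
$j(o)$.
\end{proof}

\subsection{The index and the stabilizer}

Let $y\in\cc^*$ be the restriction of $\langle y_1,\ \rangle$.

\begin{stmt}\label{stmt:radical}
We have $\cc_y=\Lambda/t\Lambda$. In particular, $\dim\cc_y=r$.
\end{stmt}

\begin{proof}
Put the alternating form $\omega$ on $\g(R)$ in normal form. Thus we complete a
basis of $\Lambda$ to a basis of $\g(R)$ by vectors $u_1,v_1,\dots,u_N,v_N$,
with $\omega(u_i,v_i)=t^{a_i}$ and with distinct pairs orthogonal.

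Modulo $t$, the radical of $\omega$ is $\cc$, which has dimension $r+2d$. So
exactly $d$ of the $a_i$ are positive. On the other hand,
$\sum a_i=j(o)\le d$ by \ref{stmt:dim} and \ref{stmt:pfaffian}. Hence each
positive $a_i$ equals $1$.

Let $\xi,\eta\in\cc$. Since both commute with $e$, any lifts
$\tilde\xi,\tilde\eta\in\g(R)$ satisfy
\[
\omega(\tilde\xi,\tilde\eta)\equiv t\,y([\xi,\eta])\pmod{t^2}.
\]
So the images of the $u_i,v_i$ with $a_i=1$ span a complement to
$\Lambda/t\Lambda$ in $\cc$ on which the form $y([\ ,\ ])$ is non-degenerate.
The subspace $\Lambda/t\Lambda$ lies in the radical of this form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
The point $y$ is generic in $\cc^*$ over $k_0(e)$. Hence $\dim\cc_y$ is the
index of $\cc$, and \ref{stmt:radical} proves the theorem for nilpotent
elements. A Springer isomorphism preserves centralizers, so the theorem also
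holds for unipotent elements.

For general $x$, use the Jordan decomposition as in \cite[\S4.2]{MT}. It
reduces the assertion to the nilpotent or unipotent part of $x$ in the
connected centralizer of the semisimple part. That group is $D$-standard and
has rank $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $\tau\in\TT(R)$ have reduction $\tau_0$. Reading $\Ad(\tau)\gamma=\gamma$
modulo $t^2$, we find that $\tau_0\in C$ and $\Ad(\tau_0)y_1-y_1\in[\g,e]$. So
the stabilizer $C_y$ contains the special fiber $\TT_{/k}$, which is smooth of
dimension $r$.

Since $y$ is generic, every point of $\cc^*$ has a stabilizer of dimension at
least $r$. The Lie algebra of the stabilizer of $y'$ is $\cc_{y'}$, and (a)
follows. By \ref{stmt:radical} we also get $C_y^o=(\TT_{/k})^o$.

Let $\NN$ be the N\'eron model of $T$ \cite[Chapter 10]{BLR}, with identity
component $\NN^o$. The group $\NN^o(R)$ is a connected pro-algebraic group over
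$k$, so its orbit through $o$ is an irreducible subset of $X$. By
\ref{stmt:dim} this orbit is a point. Thus $\NN^o(R)\subset G(R)$.

By \cite[1.7.6]{BT}, the inclusion of $T$ then extends to a morphism
$\NN^o\to G_{/R}$, which must factor through $\TT$. Since $\TT$ is smooth, the
N\'eron property gives a morphism $\TT\to\NN$. Both morphisms are the identity
on $T$, so they induce inverse isomorphisms between $\NN^o$ and $\TT^o$. This
proves (b).
\end{proof}

\subsection{Simple modules}

The argument below uses Mil'ner's map, as in \cite{FP} and \cite{To}. The new
input is the value of the index.

\begin{proof}[Proof of Theorem \ref{thm:KW}]
A quasi-logarithm gives an equivariant linear map $\g^*\to k[G]$. Pairing it
with the enveloping algebra $U(\g)$, we get an equivariant linear map
$\phi:U(\g)\to\g$ which is the identity on $\g$. Since $\ad(e)$ kills $U(\cc)$,
we have $\phi(U(\cc))\subset\cc$.

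Define $\beta:U(\cc)\to S(\cc)$ by
\[
\beta(x_1\cdots x_n)=\sum_{\pi}\ \prod_{J\in\pi}\phi(x_J)\qquad(x_i\in\cc).
\]
Here $\pi$ runs over the set partitions of $\{1,\dots,n\}$, and $x_J$ is the
ordered product of the $x_i$ with $i\in J$. Exchanging two adjacent factors
changes only the terms in which they lie in one block, and there it inserts
their bracket. So $\beta$ is well defined. It is $\cc$-equivariant, preserves
the filtrations, and induces the identity on the associated graded spaces.

It follows that the center of $U(\cc)$ has associated graded algebra
$S(\cc)^{\cc}$. Comparing growth rates, the rank of $U(\cc)$ over its center
equals the rank of $S(\cc)$ over $S(\cc)^{\cc}$.

The derivations of $k(\cc^*)$ given by $\cc$ span a space over $k(\cc^*)$ which
is closed under brackets and $p$-th powers. By Theorem \ref{thm:index}, its
dimension is $\dim\cc-r=2d$. Jacobson's Galois correspondence
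\cite[IV.8]{Jac} shows that the rank in question is $p^{2d}$. The largest
dimension of a simple module is the square root of this rank \cite{Za}.
\end{proof}

\section{Rational invariants}\label{sec:invariants}

Theorems \ref{thm:chevalley} and \ref{thm:initial} are trivial for a torus.
They are compatible with direct products, central isogenies and extensions of
the algebraically closed ground field. So it is enough to prove them over
$k_0=\overline\Q$, for $G$ quasi-simple and simply connected.

We take $k=\CC$, and keep the generic lift $\gamma$ and the set $X$ of
\S\ref{sub:lifts}. Automorphisms of $\CC$ over $k_0$ act on power series
through their coefficients. Let $F\subset\CC$ be the field generated over $k_0$
by the coordinates of $e,y_1,y_2,\dots$, and put $\Gamma=\Aut(\CC/F)$.

Choose a primitive idempotent $\varepsilon\in\Ql[W]$ belonging to $E_\OO$, and
put
\[
A=\varepsilon\,\Ql[W_a]\,\varepsilon,\qquad H=Z_d(\Fl_\gamma).
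\]
We write the action of $W_a$ on $H$ on the right.

\subsection{Cycles on the affine Steinberg variety}

Let $M$ be the $\Ql$-vector space with basis the symbols $[\Sigma_u]$, for
$u\in W_a$. Let $\Omega\subset W_a$ be finite and closed downwards in the
Bruhat order, and let $\Sigma_\Omega$ be the union of the $\Sigma_u$ with
$u\in\Omega$. By \eqref{eq:dimSigma}, the top homology of $\Sigma_\Omega$ is
the span of the $[\Sigma_u]$ with $u\in\Omega$.

If $\Omega$ is stable under $W$ on the left, forgetting $b$ is a base change of
the Springer resolution of $G$. If $\Omega$ is stable under $W_P$ on the right,
replacing $z$ by its image in $G(K)/P$ is a base change of the Springer
resolution for $P$. By \S\ref{sub:actions}, $M$ thus has a left action of $W$
and a commuting right action of $W_a$.

The span $M_W$ of the $[\Sigma_u]$ with $u\in W$ is the bimodule of
\ref{stmt:springer}(b).

\begin{stmt}\label{stmt:generate}
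We have $M=M_W\cdot\Ql[W_a]$.
\end{stmt}

\begin{proof}
Let $s$ be a simple reflection of $W_a$ with $us>u$. Let $P$ be the parahoric
subgroup with $W_P=\{1,s\}$, and let $L$ be its reductive quotient. The set
$\Omega=\{v\mid v\le us\}$ is stable under $s$, and
$\Sigma_u\cup\Sigma_{us}$ is an open subset of $\Sigma_\Omega$ which is
saturated for the projection to $G(K)/P$.

Consider a pair $(b,z)$ in relative position $u$, and let $P_z$ be the
conjugate of $P$ determined by $z$. Since $us>u$, the space
$\ii_b\cap\Lie(P_z)$ maps onto the nilradical of the Borel subalgebra defined
by $z$ in the reductive quotient of $\Lie(P_z)$. So $\Sigma_u\cup\Sigma_{us}$
is a smooth pull-back of the Steinberg variety of $L$, taken modulo $L$, and
$\Sigma_u$ is the pull-back of the diagonal.

By \ref{stmt:springer}(b) for $L$, the coefficient of $[\Sigma_{us}]$ in
$[\Sigma_u]s$ is non-zero. All other terms involve elements $v<us$. The
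assertion follows by induction on the length.
\end{proof}

\begin{stmt}\label{stmt:cyclic}
There is a natural identification $H\varepsilon=\Ql[X]$. Under it,
\[
[o]\cdot A=\Ql[X]^\Gamma .
\]
\end{stmt}

\begin{proof}
Filter $\Gr_\gamma$ by the closure order on types. This gives a $W$-stable
filtration of $H$. Let $\OO'$ be a type, with $e'\in\OO'$ and $d'=\dim\BB_{e'}$.
By \ref{stmt:dim}, the points of type $\OO'$ form a set of dimension at most
$d-d'$. Restriction to the fibers over its generic points embeds the
corresponding quotient of $H$ in a sum of copies of $Z_{d'}(\BB_{e'})$.

By \ref{stmt:springer}(a), only the type $\OO$ contributes to $H\varepsilon$,
and the fiber over each $x\in X$ contributes one line. A generator of
$Z_d(\BB_e)\varepsilon$ is fixed by $C$. It can therefore be transported to all
these fibers without ambiguity. This identifies $H\varepsilon$ with $\Ql[X]$.

Let $M(\OO)\subset M$ be the span of those $[\Sigma_u]$ on which the reduction
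of $\xi$ lies in $\overline\OO$. It is the top homology of a closed subset
defined by a condition on $\xi$, so it is a sub-bimodule. Restriction to the
fiber over $\gamma$ gives a map of bimodules
\[
\res:M(\OO)\longrightarrow Z_{2d}(\BB_e\times\Fl_\gamma)=Z_d(\BB_e)\otimes H.
\]

We claim that the image of $\res$ is the space of $\Gamma$-invariants. The
image is certainly invariant. Conversely, take a $\Gamma$-orbit of
$2d$-dimensional components of $\BB_e\times\Fl_\gamma$. It is the generic fiber
of an irreducible subvariety of some $\Sigma_\Omega$ which dominates
$\OO\times\g^{n-1}$. By \eqref{eq:dimSigma}, this subvariety has the dimension
of $\Sigma_\Omega$, so its closure is that of some $\Sigma_u$. Then
$\res[\Sigma_u]$ is the sum over the given orbit. This proves the claim.

By \ref{stmt:springer}(b), the space $\varepsilon M_W\varepsilon$ is spanned by
a single vector $\mu\in M(\OO)$, and $\varepsilon M_W=\mu\,\Ql[W]$. Now
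\ref{stmt:generate} gives
\[
\varepsilon M\varepsilon=\mu A\subset M(\OO).
\]

The line $\varepsilon Z_d(\BB_e)$ is fixed by $\Gamma$, since $\Gamma$ permutes
the components of $\BB_e$ through $C/C^o$. Multiplying the claim by
$\varepsilon$ on both sides, we obtain $\res(\mu)A=\Ql[X]^\Gamma$. Finally,
$\mu$ is supported on triples with $z\in\BB$. So $\res(\mu)$ is a multiple of
$[o]$, and it is non-zero because $[o]\in\Ql[X]^\Gamma$.
\end{proof}

\subsection{Conjugacy of generic lifts}

\begin{stmt}\label{stmt:conjugate}
Let $\theta\in\Aut(\CC/k_0)$ satisfy $\chi(\theta\gamma)=\chi(\gamma)$. Then
$\theta\gamma$ is conjugate to $\gamma$ under $G(R)$.
\end{stmt}

\begin{proof}
Consider the group
\[
\GG=\{(g,\theta')\in G(K)\rtimes\Aut(\CC/k_0)\mid
\Ad(g)\theta'\gamma=\gamma\}.
\]
It contains $\Gamma$, and it contains $T(K)$ as a normal subgroup. It acts on
$\Fl_\gamma$ and on $X$. Its action on $H\varepsilon=\Ql[X]$ is the permutation
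action, and it commutes with $A$.

Put $\overline X=X/T(K)$, so that $\Ql[\overline X]$ is the space of
$T(K)$-coinvariants of $H\varepsilon$. By \ref{stmt:yun}, the set $\overline X$
is finite, and the kernel of $\Ql[W_a]\to\Ql[W]$ acts nilpotently on the
coinvariants of $H$. Since $\varepsilon\Ql[W]\varepsilon=\Ql\varepsilon$, we
conclude:
\begin{center}
$(*)$\quad each element of $A$ acts on $\Ql[\overline X]$ as a scalar plus a
nilpotent operator.
\end{center}

Let $Y\subset\overline X$ be the $\GG$-orbit of the image $\bar o$ of $o$, and
let $\sigma=\sum_{x\in Y}[x]$. The $\Gamma$-orbits in $X$ are finite by
\ref{stmt:dim}, so the invariant vector $\sigma$ lifts to $\Ql[X]^\Gamma$. By
\ref{stmt:cyclic} there is $a\in A$ with $[\bar o]a=\sigma$. Since $a$ commutes
with $\GG$, we have $[x]a=\sigma$ for every $x\in Y$.

In particular $\sigma a=|Y|\,\sigma$, so $a$ is not nilpotent on
$\Ql[\overline X]$. By $(*)$ it is invertible. But it takes the same value on
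all the vectors $[x]$ with $x\in Y$. Hence $Y=\{\bar o\}$.

Now use \ref{stmt:stable} to choose $g\in G(K)$ with
$\Ad(g)\theta\gamma=\gamma$. The element $(g,\theta)\in\GG$ sends $o$ to
$gG(R)$. Since $Y=\{\bar o\}$, we can write $g=\tau g'$ with $\tau\in T(K)$ and
$g'\in G(R)$. Then $\Ad(g')\theta\gamma=\gamma$.
\end{proof}

\subsection{The Puiseux expansion of a generic lift}

The splitting field of $T$ is $\CC((s))$, where $s^m=t$ for some $m$. Fix a
primitive $m$-th root of unity $\zeta$. We can write
\[
\gamma=\Ad(g)h,\qquad g\in G(\CC((s))),\qquad
h=\sum_{i\ge1}h_is^i\in s\h[[s]].
\]
There is a unique $w\in W$ with $h(\zeta s)=wh(s)$, and it has order $m$. Let
$\h_i$ be the $\zeta^i$-eigenspace of $w$, so that $h_i\in\h_i$. Put
\[
\bar h=h_1+\dots+h_m\in\h_1\oplus\dots\oplus\h_m=\h,\qquad
L_a=\prod_{i\ge a}s^i\h_i .
\]
We use $\Ad(g)$ to identify $\ttt$ with $\bigcup_aL_a$.

Let $F_2\subset F$ be the subfield generated over $k_0$ by the coordinates of
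$e$ and $y_1$. Coordinates on the spaces $\h_i$ are taken with respect to bases
defined over $k_0$.

\begin{stmt}\label{stmt:derivations}
The coordinates of $h_1,h_2,\dots$ are algebraically independent over $k_0$.
Those of $h_1,\dots,h_m$ are algebraic over $F_2$.
\end{stmt}

\begin{proof}
Let $\pr:\g(K)\to\ttt$ be the orthogonal projection; it kills $[\g(K),\gamma]$.
Since $\Lambda$ is a direct summand of the self-dual lattice $\g(R)$, the image
$\pr(\g(R))$ is the dual lattice $\Lambda^\vee$. Note also that
$tL_0^\vee=L_1$.

Let $\partial$ be a $k_0$-derivation of $\CC$, acting on series through their
coefficients. Differentiating $\gamma=\Ad(g)h$ gives
$\partial h=\pr(\partial\gamma)$. By genericity, as $\partial$ varies,
$\partial\gamma$ takes all values in
\[
[\g,e]+t\g(R)=[\g(R),\gamma]+t\g(R).
\]
So $\partial h$ takes exactly the values in $t\Lambda^\vee$.

Since $\partial h\in L_1=tL_0^\vee$, it follows that $\Lambda\supset L_0$. The
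reverse inclusion holds because the elements of $\g(R)$ have integral
invariants. Thus $\Lambda=L_0$, and $\partial h$ takes all values in $L_1$.
This gives the algebraic independence.

If $\partial$ vanishes on $F_2$, then $\partial\gamma\in t^2\g(R)$. Hence
$\partial h\in t^2\Lambda^\vee=L_{m+1}$, that is, $\partial h_i=0$ for
$i\le m$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chevalley}]
The field $F_2$ is the function field of $\OO\times\g$ over $k_0$. Let $E$ be
its subfield of invariants under $G(k_0[t]/t^2)$. For $e_0\in\OO(k_0)$,
restriction to $\{e_0\}\times\g$ identifies $E$ with the field of
$C_G(e_0)$-invariant rational functions on $\g/[\g,e_0]$. So $E$ is the field
of coadjoint invariants of the theorem. By Theorem \ref{thm:index} and
Rosenlicht's theorem, it has transcendence degree $r$.

By \ref{stmt:derivations}, the field $E_0=k_0(\bar h)^{C_W(w)}$ is a copy of
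$k_0(\h)^{C_W(w)}$. We must prove that $E_0=E$.

Let $F_0\subset F$ be the field generated over $k_0$ by the coefficients of
$\chi(\gamma)=\chi(h)$. It is the fixed field of $\Aut(\CC/F_0)$. Let
$\theta\in\Aut(\CC/F_0)$.

On the one hand, $\theta h=vh$ for some $v\in W$. Both $h$ and $\theta h$ are
regular and are multiplied by $w$ under $s\mapsto\zeta s$, so $v\in C_W(w)$.
Hence $\theta$ fixes $E_0$, and $E_0\subset F_0$.

On the other hand, $\theta\gamma$ is $G(R)$-conjugate to $\gamma$ by
\ref{stmt:conjugate}. Hence $\theta$ fixes $E$, and $E\subset F_0$.

By \ref{stmt:derivations}, $E_0$ is algebraic over $F_2$. Since $F$ is purely
transcendental over $F_2$, we get $E_0\subset F_2$. The group $G(k_0[[t]])$
acts on $F$ by conjugating $\gamma$, and it fixes $F_0$. Therefore
$E_0\subset E$. Both fields have transcendence degree $r$, so $E$ is algebraic
over $E_0$.

Finally, $E\subset F_0\subset k_0(h_1,h_2,\dots)^{C_W(w)}$. The field
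$k_0(h_1,h_2,\dots)$ is purely transcendental over $k_0(\bar h)$ by
\ref{stmt:derivations}. So $E\subset k_0(\bar h)^{C_W(w)}=E_0$.
\end{proof}

\subsection{Initial components}

Grade $k_0[\h]$ by giving the linear forms on $\h_i$ the degree $i$, for
$1\le i\le m$. Let $\nu$ be the valuation on $k_0(\h)$ given by the lowest
degree, and write $\ini(f)$ for the lowest term of $f$.

\begin{stmt}\label{stmt:decomposition}
The stabilizer of $\nu$ in $W$ is $C_W(w)$.
\end{stmt}

\begin{proof}
An element of $C_W(w)$ preserves the grading. Conversely, an element fixing
$\nu$ preserves the filtration of $\h^*$ by degree. The eigenspaces of $w$ are
orthogonal for a $W$-invariant positive definite Hermitian form. So the element
preserves each eigenspace, and it commutes with $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:initial}]
Let $0\ne f\in k_0[\g]^G=k_0[\h]^W$. The leading coefficient of the series
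$f(\gamma)$ is ${}^e\!f(y)$. By \ref{stmt:derivations}, the leading coefficient
of $f(h)$ is $\ini(f)(\bar h)$. Since $f(\gamma)=f(h)$, the isomorphism of
Theorem \ref{thm:chevalley} takes $\ini(f)$ to ${}^e\!f$.

It remains to show that the elements $\ini(f)$ generate $k_0(\h)^{C_W(w)}$.
This field is generated by the non-zero homogeneous polynomials
$\varphi\in k_0[\h]^{C_W(w)}$. Fix such a $\varphi$. By
\ref{stmt:decomposition} and the approximation theorem for valuations, there is
$a\in k_0(\h)$ with
\[
\nu(a-1)>0,\qquad \nu(v(a\varphi))>\nu(\varphi)\quad\text{for all }
v\in W\smallsetminus C_W(w).
\]
The sum $\sum_{v\in W}v(a\varphi)$ is $W$-invariant, and its lowest term is
$|C_W(w)|\,\varphi$. Write this sum as $f_1/f_2$ with $f_1,f_2\in k_0[\h]^W$.
Then $|C_W(w)|\,\varphi=\ini(f_1)/\ini(f_2)$, which completes the proof.
\end{proof}

\end{document}
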